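\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\N}{{\mathcal{N}}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title{Coarse and uniform embeddings of Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a linearization theorem for maps from the Schatten class $S_p$,
$p\neq2$, to noncommutative $L_q$-spaces. As a consequence, for $0<p,q<\infty$,
$S_p$ embeds coarsely or uniformly into such a space if and only if $p=2$,
$p=q$ or $q<p<2$, and for $p\neq 2$ no snowflake of $S_p$ embeds
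bi-Lipschitzly into any of them.
\end{abstract}
\maketitle

\section{Introduction}

This note is about the nonlinear geometry of noncommutative $L_p$-spaces. Our
notation is that of \cite{PX}: $L_q(\M)$ is the $L_q$-space of an arbitrary von
Neumann algebra $\M$, $S_p$ is the Schatten class and $S_p^n$ is $M_n$ with the
quasi-norm of $S_p$. For a map $f$ between quasi-Banach spaces, put
$$\rho_f(t)=\inf_{\|x-y\|\geq t}\|f(x)-f(y)\|,\qquad
\omega_f(t)=\sup_{\|x-y\|\leq t}\|f(x)-f(y)\|.$$
It is a coarse embedding if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as
$t\to\infty$, and a uniform embedding if $\rho_f(t)>0$ for $t>0$ and
$\omega_f(t)\to0$ as $t\to0$. Snowflake embeddings, for which $\|f(x)-f(y)\|$ is
equivalent to $\|x-y\|^\theta$ for some $0<\theta<1$, are of both kinds.

The commutative picture was completed by Mendel and Naor \cite{MN1,MN2}: $L_p$
embeds coarsely, or uniformly, into $L_q$ exactly when $p\leq\max\{q,2\}$. For
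$p<q$ there is even a snowflake embedding. We consider the same problem for
Schatten classes. In the Banach range, metric cotype \cite{MN2} gives an
obstruction when $q>1$ and $p>\max\{q,2\}$. The case $q=2$ is also understood.
A space that embeds into Hilbert space is a linear subspace of a commutative
$L_0$ \cite{AMM,Ran}, and Pisier's property $(\alpha)$ \cite{P} excludes this
for $S_p$, $p\neq2$. For related work on commutative targets we refer to
\cite{E}, and we claim no novelty for them. For noncommutative targets, the
range $p<q$, $q\ne2$, was open as far as we know. For instance, does the trace
class embed coarsely into some $S_q$ with $1<q<\infty$, or $S_3$ into $S_4$? The
diagonal $\ell_p$ gives no obstruction here, and the unit balls of $S_p$ and
$S_q$ are uniformly homeomorphic \cite{Ray}.

We show that the answers are negative, and that for all $0<p,q<\infty$ a coarse
or uniform embedding of $S_p$ into a noncommutative $L_q$-space exists only when
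a linear one does. For $p<q<2$, we get the optimal estimate in terms of the size
of the matrices. We also find that $S_p$, $p\neq2$, contains none of its own
snowflakes, whereas every Banach space does so in the weaker sense of average
distortion \cite{N}.

We use a result from Ricard's work on anticommutators \cite{R3}. His
inequality $\|xd^{1+\alpha}\|_q\leq C\|d\|_s^\alpha\|dx+xd\|_p$ yields the
Lipschitz estimate for the Mazur maps below exponent 1. Together with
\cite{R1,R2}, it lets us carry almost invariant vectors from $L_q$ to $L_2$ and
back, with a power loss, for every $q>0$. One step of our argument resembles its
proof. An average provides some parameters for which a vector is almost
invariant. Then unitary invariance and a relation in the group lead to the
parameter that matters, on which the average said nothing. That relation
involves $t$ and $2t$ in \cite{R3}, and three consecutive integers here.

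Several other ingredients are standard. Averaging an embedding into a cocycle
goes back to \cite{AMM}, see \cite{NP} for $L_q$-valued maps. Representations
are conjugated by Mazur maps in \cite{BFGM,O}, and these maps were recently
applied to metric inequalities in noncommutative $L_q$-spaces in
\cite{LWZ,GJXZ}. The final limiting argument is that of Hyers \cite{H}.

Throughout, $r=\min\{1,q\}$, so that $\|\cdot\|_q^r$ is subadditive. The letters
$C$ and $C_q$ denote constants depending at most on $q$, whose value is not fixed.

\section{Linearization}
\subsection{Main result}

\begin{thm}\label{main}
Let $0<p,q<\infty$ with $p\neq2$, and let $f:S_p\to L_q(\M)$ be any map with
$\omega_f(1)<\infty$. There are a von Neumann algebra $\N$ and a real linear map
$T:S_p\to L_q(\N)$ such that for all $x\in S_p$
$$\rho_f(\|x\|_p)\leq C_q\big(\|Tx\|_q+\omega_f(1)\big),\qquad
\|Tx\|_q\leq C_q\|x\|_p\,\inf_{t\geq1}\frac{\omega_f(t)}t.$$
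\end{thm}

We rely on two known results. First, ultraproducts of noncommutative
$L_q$-spaces are noncommutative $L_q$-spaces for $0<q<\infty$ \cite{Ray}. The
second one concerns the Mazur map $\Phi(w)=w|w|^{q/2-1}$ from $L_q$ to $L_2$. Set
$a=\min\{1,q/2\}$ and $a'=\min\{1,2/q\}$.

\begin{thm}[Ricard]\label{maz}
For $v,w$ in the unit ball of any noncommutative $L_q$-space,
$$\|\Phi(v)-\Phi(w)\|_2\leq C_q\|v-w\|_q^{a},\qquad
\|v-w\|_q\leq C_q\|\Phi(v)-\Phi(w)\|_2^{a'}.$$
\end{thm}

This is in \cite{R1} for $q\geq1$. For $q<1$, the first inequality is in
\cite{R2} and the second one in \cite{R3}. They improve on \cite{PR}.

The group $K=U(n)\times U(n)$ acts isometrically on $S_p^n$ by
$(k_1,k_2)z=k_1zk_2^*$. We begin by making $f$ equivariant.

\begin{lemma}\label{coc}
Let $f:S_p^n\to L_q(\M)$ with $\omega_f(1)\leq1$. There are a noncommutative
$L_q$-space $Y$, a Hilbert space $H$, linear isometric representations of
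$M_n\rtimes K$ on $Y$ and $H$, both denoted by $\pi$, an equivariant map
$\Phi:Y\to H$ satisfying the inequalities of Theorem \ref{maz}, and a map
$b:M_n\to Y$ such that for $y,z\in M_n$ and $l\in K$
\begin{equation}\label{cocid}
b(y+z)=b(y)+\pi(y)b(z),\qquad b(lz)=\pi(l)b(z),
\end{equation}
\begin{equation}\label{size}
\rho_f(\|z\|_p)^r-2\leq\|b(z)\|^r\leq\omega_f(\|z\|_p)^r+2.
\end{equation}
\end{lemma}

\begin{proof}
Subdividing segments gives $\omega_f(t)^r\leq\lceil t\rceil$. Cut $M_n$ into
countably many cubes of diameter at most 1, and let $f'$ be equal on each cube to
one of the values of $f$ on it. Then $f'$ is measurable and $\|f-f'\|_q\leq1$
everywhere.

Equip $\Omega=K\times M_n$ with the product of the Haar probability and the
Lebesgue measure. The formulas
$$\pi(z)\phi(k,x)=\phi(k,x+kz),\qquad \pi(l)\phi(k,x)=\phi(kl,x)$$
define an isometric representation of $M_n\rtimes K$ on
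$L_q(\Omega;L_q(\M))=L_q(L_\infty(\Omega)\overline\otimes\M)$, and on the
corresponding $L_2$-space. The Mazur map acts pointwise, so it is equivariant.
Let $Y$ and $H$ be the ultrapowers of these two spaces along a free ultrafilter
on the integers. Both $\pi$ and $\Phi$ pass to them.

Let $B_i\subset M_n$ be the Euclidean ball of radius $i$, and let $b(z)$ be the
class of the sequence
$$b_i(z)(k,x)=|B_i|^{-1/q}\,1_{B_i}(x)\big(f'(x+kz)-f'(x)\big).$$
Then \eqref{size} and the second identity in \eqref{cocid} are clear. The value
of $b_i(y+z)-b_i(y)-\pi(y)b_i(z)$ at $(k,x)$ is
$$|B_i|^{-1/q}\big(1_{B_i}(x)-1_{B_i}(x+ky)\big)\big(f'(x+ky+kz)-f'(x+ky)\big).$$
This tends to $0$ in $L_q$, as $|B_i\triangle(B_i-ky)|/|B_i|\to0$ uniformly in $k$.
\end{proof}

Let us note two consequences of \eqref{cocid}. The first one is
\begin{equation}\label{sym}
b(y+z)-b(y)-b(z)=(\pi(y)-1)b(z)=(\pi(z)-1)b(y).
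\end{equation}
Next, $\|b(\cdot)\|$ is constant on the orbits of $K$, and any $\lambda\in\bC$ is
a sum of at most $|\lambda|+2$ numbers of modulus one. Hence
\begin{equation}\label{scal}
\|b(\lambda z)\|^r\leq(|\lambda|+2)\|b(z)\|^r.
\end{equation}

The next lemma is a nonlinear form of property $(\alpha)$ for Hilbert spaces. A
sign matrix is a matrix with entries $\pm1$, and $D_u$ is the diagonal matrix
with diagonal $u$.

\begin{lemma}\label{hilb}
Let $\sigma$ be a unitary representation of the additive group $M_N(\bZ)$ and
$\xi$ a vector. Let $h,h'\in M_N$ be sign matrices and $j\geq1$ an integer. There
are $\ep,\ep'\in\{-1,1\}^N$ and $u,v\in\{-1,0,1\}^N$ such that, with an absolute
constant $C$,
$$\|\sigma(jD_\ep hD_{\ep'})\xi-\xi\|\leq Cj\,\|\sigma(D_uh'D_v)\xi-\xi\|.$$
\end{lemma}

\begin{proof}
Choose all coordinates independently. Those of $\ep,\ep'$ are uniform signs, and
those of $u,v$ take the values $-1,0,1$ with probabilities
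$\frac14,\frac12,\frac14$. It is enough to compare the mean squares of the two
sides. By the spectral theorem, we may assume that $\sigma$ is a character
$\chi(A)=\exp(i\sum\theta_{kl}A_{kl})$ with $|\theta_{kl}|\leq\pi$. Put
$s=\sum\theta_{kl}^2$. As the variables $\ep_k\ep'_l$ are orthonormal,
$$\bE|1-\chi(jD_\ep hD_{\ep'})|^2\leq\min\{4,j^2s\}\leq4j^2\min\{1,s\}.$$

It remains to bound $\bE|1-\chi(D_uh'D_v)|^2$ from below by a multiple of
$\min\{1,s\}$. Changing the signs of the $\theta_{kl}$, we may assume that all
entries of $h'$ are 1. For real numbers $\phi_l$,
\begin{equation}\label{lazy}
\bE\big|1-e^{i\sum v_l\phi_l}\big|^2
=2-2\prod_l\Big(1-\frac{|1-e^{i\phi_l}|^2}4\Big)
\geq\frac14\min\Big\{1,\sum_l|1-e^{i\phi_l}|^2\Big\}.
\end{equation}
Let $Z_l=|1-\exp(i\sum_ku_k\theta_{kl})|^2$, $Z=\sum_lZ_l$ and
$s_l=\min\{1,\sum_k\theta_{kl}^2\}$. By \eqref{lazy} for $u$, we have
$\bE Z_l\geq s_l/\pi^2$. Since $Z_l\leq4$ and
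$\bE(\sum_ku_k\theta_{kl})^4\leq3(\sum_k\theta_{kl}^2)^2$, we also have
$\|Z_l\|_2\leq4s_l$. Thus $\|Z\|_2\leq4\pi^2\bE Z$ and
$\bE Z\geq\min\{1,s\}/\pi^2$. By the Paley--Zygmund inequality, $Z\geq\frac12\bE Z$
with a probability bounded below by an absolute constant. Finally \eqref{lazy}
for $v$ gives, for an absolute $c>0$,
$$\bE|1-\chi(D_uh'D_v)|^2\geq\tfrac14\,\bE\min\{1,Z\}\geq c\min\{1,s\}.$$
\end{proof}

We also need an inequality of Landau--Kolmogorov type.

\begin{lemma}\label{lk}
If $U$ is a linear isometry of $Y$ and $w\in Y$, then
$$\|(U-1)w\|\leq C_q\|w\|^{1-r^2/4}\,\|(U-1)^3w\|^{r^2/4}.$$
\end{lemma}

\begin{proof}
Let $\Delta=U-1$. From $k\Delta=(U^k-1)-\sum_{i=0}^{k-1}(U^i-1)\Delta$ we get,
for all integers $k\geq1$,
$$k^r\|\Delta w\|^r\leq2\|w\|^r+k^2\|\Delta^2w\|^r.$$
It follows that $\|\Delta w\|\leq C\|w\|^{1-r/2}\|\Delta^2w\|^{r/2}$. Indeed this
is trivial if $\|\Delta^2w\|>\|w\|$. Otherwise take for $k$ the integer part of
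$(\|w\|/\|\Delta^2w\|)^{r/2}$, or let $k\to\infty$ if $\Delta^2w=0$. To conclude,
apply the same inequality to $\Delta w$ and use $\|\Delta w\|\leq2^{1/r}\|w\|$.
\end{proof}

We come to the key estimate. Take $n=2mN$, write $M_n=M_m\otimes M_N\otimes M_2$
and identify $z\in M_m\otimes M_N$ with $z\otimes e_{11}$. Let $\gamma=a'r^2/4$.

\begin{lemma}\label{key}
Let $b$ be given by Lemma \ref{coc}. Let $h,h'\in M_N$ be sign matrices, $j\geq1$
an integer and $y\in M_m$ with $\|y\|_p\|h'\|_p\leq1$. Then for $z'=2jy\otimes h$
and every $z\in M_m\otimes M_N$,
$$\|b(z+z')-b(z)-b(z')\|\leq C_q\,j^\gamma\,\|b(z)\|^{1-a\gamma}.$$
\end{lemma}

\begin{proof}
Put $w=b(z)$ and $U=\pi(z')$. By \eqref{sym} we have to estimate $(U-1)w$, and we
may assume $w\ne0$. Let $\eta=j\|w\|^{-a}$. For $s=0,\dots,9$, consider
$$P_s=\begin{bmatrix}1&s\\ s&s^2\end{bmatrix},\qquad
Q_s=\begin{bmatrix}s^2&-s\\ -s&1\end{bmatrix},\qquad
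U_s=\pi(jy\otimes h\otimes Q_s).$$
After division by $1+s^2$, the matrices $P_s$ and $Q_s$ are complementary
orthogonal projections of rank one. Since $P_s$ is quadratic in $s$, Lagrange
interpolation gives, for distinct $s_1,s_2,s_3\in\{1,\dots,9\}$,
\begin{equation}\label{lag}
e_{11}=P_0=\lambda_1P_{s_1}+\lambda_2P_{s_2}+\lambda_3P_{s_3},
\end{equation}
where the $|\lambda_i|$ are bounded by an absolute constant $\Lambda$.

We claim that for $1\leq s\leq9$ and $|\lambda|\leq\Lambda$,
\begin{equation}\label{orth}
\|(U_s-1)\,b(\lambda z\otimes P_s)\|\leq C\|w\|\,\eta^{a'}.
\end{equation}
Let $w'=b(\lambda z\otimes P_s)$. As $z\otimes P_s$ is unitarily conjugate to
$(1+s^2)z\otimes e_{11}$, \eqref{scal} shows that $\|w'\|\leq R$, where
$R=C_q\|w\|$. Set $\xi=\Phi(w'/R)$ and $\sigma(A)=\pi(y\otimes A\otimes Q_s)$ for
$A\in M_N(\bZ)$. If $A=D_uh'D_v$ with $u,v\in\{-1,0,1\}^N$, then
$\|y\otimes A\otimes Q_s\|_p\leq82$. So by \eqref{sym} and \eqref{size},
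$$\|\sigma(A)w'-w'\|\leq2^{1/r}\|b(y\otimes A\otimes Q_s)\|\leq C.$$
The first inequality of Theorem \ref{maz} gives
$\|\sigma(A)\xi-\xi\|\leq CR^{-a}$. By Lemma \ref{hilb}, there are signs
$\ep,\ep'$ with
$$\|\sigma(jD_\ep hD_{\ep'})\xi-\xi\|\leq C\eta.$$
To remove the signs, consider the selfadjoint unitaries
$$V_\ep=\frac1{1+s^2}\big(1\otimes1\otimes P_s+1\otimes D_\ep\otimes Q_s\big).$$
The element $l=(V_\ep,V_{\ep'})$ of $K$ fixes $\lambda z\otimes P_s$, so $\pi(l)$
fixes $w'$ and hence $\xi$. Moreover
$\pi(l)U_s\pi(l)^{-1}=\sigma(jD_\ep hD_{\ep'})$. Thus $\|U_s\xi-\xi\|\leq C\eta$,
and the second inequality of Theorem \ref{maz} gives \eqref{orth}.

Now we use the group law. Since $Q_{s-1}-2Q_s+Q_{s+1}=2e_{11}$, we have
$$U=U_{s-1}U_s^{-2}U_{s+1}.$$
Telescoping, $U-1$ is a sum of four terms $\pm V(U_t-1)$, with $|t-s|\leq1$ and
$V$ in the commutative group $\pi(M_n)$. Multiply the expressions obtained for
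$s=2$, $5$ and $8$. Then $(U-1)^3$ is a sum of 64 terms
$$\pm V(U_{s_1}-1)(U_{s_2}-1)(U_{s_3}-1),$$
where $s_1,s_2,s_3\in\{1,\dots,9\}$ are distinct. For each such triple,
\eqref{lag} and \eqref{cocid} give a decomposition
$$w=\sum_{i=1}^3V_i\,b(\lambda_iz\otimes P_{s_i}),\qquad V_i\in\pi(M_n).$$
On the $i$-th summand, we apply the factor $U_{s_i}-1$ first and use
\eqref{orth}. This proves $\|(U-1)^3w\|\leq C\|w\|\eta^{a'}$. By Lemma \ref{lk},
$\|(U-1)w\|\leq C\|w\|\eta^\gamma$, which is the result.
\end{proof}

When $N$ is a power of 2, let $W$ be the Walsh matrix, a sign matrix such that
$W/\sqrt N$ is unitary. Let $J$ be the matrix with all entries 1. Then
$$\|W\|_p=N^{1/2+1/p},\qquad\|J\|_p=N.$$

\begin{proof}[Proof of Theorem \ref{main}]
If $\omega_f(1)=0$, then $f$ is constant and we take $T=0$. So assume
$\omega_f(1)=1$. For $m\geq1$, let $N=2^m$ and let $b_m:M_{2mN}\to Y_m$ be given
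by Lemma \ref{coc} for the restriction of $f$ to $S_p^{2mN}$. Take $(h,h')=(W,J)$
if $p<2$ and $(h,h')=(J,W)$ if $p>2$. In both cases
$\|h'\|_p/\|h\|_p=N^{-|1/p-1/2|}$, which tends to 0. Define
$$g_m(x)=b_m\big(x\otimes h/\|h\|_p\big),\qquad x\in M_m.$$
Given two finitely supported matrices $x,x'$, Lemma \ref{key} applies for all
large $m$ with $j=1$ and $y=x'/(2\|h\|_p)$. Let $L_q(\N)$ be an ultraproduct of
the $Y_m$ along a free ultrafilter, and let $g(x)$ be the class of $(g_m(x))_m$.
Then $g$ satisfies \eqref{size}, and with $\kappa=a\gamma\in(0,1)$,
\begin{equation}\label{add}
\|g(x+x')-g(x)-g(x')\|\leq C\|g(x)\|^{1-\kappa}.
\end{equation}

Fix $x$ and let $w_k=2^{-k}g(2^kx)$. By \eqref{add},
$$\|w_{k+1}-w_k\|\leq C2^{-k\kappa}\|w_k\|^{1-\kappa}.$$
Hence $1+\|w_{k+1}\|^r\leq(1+C2^{-k\kappa r})(1+\|w_k\|^r)$, so that
$\|w_k\|\leq C(1+\|g(x)\|)$ for all $k$. It follows that $(w_k)$ converges, and
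that its limit $Tx$ satisfies
$$\|Tx-g(x)\|\leq C(1+\|g(x)\|)^{1-\kappa}.$$
As $\kappa>0$, the quantities $1+\|Tx\|$ and $1+\|g(x)\|$ are equivalent, with
constants depending only on $q$. By \eqref{size}, we get
$\rho_f(\|x\|_p)\leq C(1+\|Tx\|)$, and $\|Tx\|\leq C\omega_f(t)$ whenever $t\geq1$
and $\|x\|_p\leq t$.

Applying \eqref{add} to $2^kx$ and $2^kx'$ and dividing by $2^k$, we see that $T$
is additive. Being bounded on the unit ball, it is continuous and real linear.
Both inequalities follow for finitely supported matrices. They extend to $S_p$,
as every element is a limit of finitely supported matrices of the same
quasi-norm.
\end{proof}

\begin{rk}{\rm
The proof uses orthogonal supports with respect to nine different bases of
$\bC^2$. These are not available in $\ell_p$, for which the statement is false by
\cite{MN1}. It is false for $S_2$ too, since a Hilbert space contains its
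snowflakes.}
\end{rk}

\subsection{Applications to embeddings}

\begin{thm}\label{class}
For $0<p,q<\infty$, the following are equivalent:
\begin{enumerate}
\item $S_p$ embeds coarsely into $L_q(\M)$ for some $\M$;
\item $S_p$ embeds uniformly into $L_q(\M)$ for some $\M$;
\item $S_p$ is isomorphic to a linear subspace of $L_q(\M)$ for some $\M$;
\item $p=2$, or $p=q$, or $q<p<2$.
\end{enumerate}
In particular, for $p<q$, the space $S_p$ embeds coarsely or uniformly into $S_q$
if and only if $p=2$.
\end{thm}

\begin{proof}
In (3), real linearity is enough. Indeed, write a real linear embedding as
$T_1+T_2$ with $T_1$ linear and $T_2$ antilinear. Then $x\mapsto(T_1x,(T_2x)^*)$
is a complex linear embedding into $L_q(\M\oplus\M)$.

Clearly (3) implies (1) and (2). Conversely, let $f$ be a coarse or a uniform
embedding. We may assume $p\neq2$, as a column of $S_q$ is a Hilbert space. Let
$C_q$ be the constant in Theorem \ref{main}. In both cases there are $\delta,t>0$
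with $\rho_f(\delta t)>2C_q\omega_f(\delta)$. The bounded map $T$ associated with
$f(\delta\,\cdot)$ is then bounded below on the sphere of radius $t$, which gives
(3).

The equivalence of (3) and (4) belongs to the known linear theory. Assume (3), so
that $\ell_p$ embeds into $L_q(\M)$. If $q\leq2$, this space has type $q$ and
cotype 2 \cite[Section 5]{PX}, so $q\leq p\leq2$. If $q>2$, each of its infinite
dimensional closed subspaces is isomorphic to a Hilbert space or contains
$\ell_q$ \cite{RX}, so $p\in\{2,q\}$.

For the converse, only $q<p<2$ needs an argument, and we recall that of Junge
\cite{J}. For a selfadjoint $x\in M_n$, let $x_i$ be its copy in the $i$-th factor
of the tracial infinite tensor product of $M_n$. The $x_i$ are commuting
independent variables. Let $(\ep_i)$ be independent signs and $(\Gamma_i)$ the
arrival times of an independent Poisson process. By the LePage representation,
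$\sum_i\ep_i\Gamma_i^{-1/p}x_i$ is $p$-stable, with $L_q$ quasi-norm proportional
to $\|x\|_p$. A general matrix $x$ is replaced by
$x\otimes e_{12}+x^*\otimes e_{21}$, and after normalization one takes an
ultraproduct over $n$.
\end{proof}

Even when embeddings exist, they cannot grow sublinearly.

\begin{cor}\label{snow}
Let $0<p,q<\infty$ with $p\neq2$. Every coarse or uniform embedding
$f:S_p\to L_q(\M)$ satisfies $\inf_{t\geq1}\omega_f(t)/t>0$. Thus there is no
snowflake embedding of $S_p$ into any $L_q(\M)$, in particular none into $S_p$
itself.
\end{cor}

\begin{proof}
Otherwise $\liminf_{t\to\infty}\omega_f(t)/t=0$. The map $T$ in the previous proof
would then vanish by Theorem \ref{main}, although it is bounded below.
\end{proof}

So far, any moduli of power type in Theorem \ref{maz} would have been enough. The
exact value of $a$ gives an optimal estimate in finite dimension.

\begin{thm}\label{sharp}
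Let $0<p<q<2$. There is a constant $C_{p,q}$ such that for every $n$, every map
$f:S_p^n\to L_q(\M)$ and every $t>0$,
$$\rho_f\big(n^{1/p-1/q}\,t\big)\leq C_{p,q}\,\omega_f(t).$$
\end{thm}

The factor $n^{1/p-1/q}$ cannot be replaced by one of larger order, because the
identity from $S_p^n$ to $S_q^n$ has $\omega(t)=t$ and $\rho(t)=n^{1/q-1/p}t$.

\begin{proof}
The case $n=1$ is trivial. Let $N$ be a power of 2 with $n/4<N\leq n/2$. By
rescaling, and since $\omega_f(ct)^r\leq\lceil c\rceil\omega_f(t)^r$, it is enough
to prove that $\rho_f(N^{1/p-1/q})\leq C$ when $\omega_f(1)=1$. Let $b$ be given
by Lemma \ref{coc} for the restriction of $f$ to $S_p^{2N}$, and set
$$z_t=tW/\sqrt N,\qquad\beta(t)=\|b(z_t)\|,\qquad t_k=2^kN^{-1/q},\qquad
A=\beta(t_0).$$
As $\|z_{t_0}\|_p=N^{1/p-1/q}$, by \eqref{size} we have to show that $A\leq C$.

We first check that
\begin{equation}\label{up}
\beta(t)\leq3^{1/r}N^{1/q}\qquad\text{for }0<t\leq1.
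\end{equation}
By unitary invariance and \eqref{size}, it suffices to see that
$\|b(x+y)\|^q\leq\|b(x)\|^q+\|b(y)\|^q$ for diagonal $x,y$ with disjoint supports.
This is clear if $q\leq1$. For $1<q<2$, the map
$$(w_1,w_2,w_3,w_4)\mapsto\tfrac12(w_1+w_2-w_3-w_4,\ w_2+w_3-w_4-w_1)$$
is a contraction from $\ell_q^4(L_q)$ to $\ell_q^2(L_q)$, by interpolation between
the exponents 1 and 2. Applied to the edges of the quadrilateral $0$, $b(x)$,
$b(x+y)$, $b(y)$, it gives Enflo's inequality
$$\|b(x+y)\|^q+\|b(x-y)\|^q\leq2\|b(x)\|^q+2\|b(y)\|^q.$$
The two terms on the left are equal by unitary invariance, whence \eqref{up}.

Next we use Lemma \ref{key} with $m=1$, $(h,h')=(W,J)$, $j=\lceil t\sqrt N\rceil$
and $y=t/(2j\sqrt N)$. We have $|y|\,\|J\|_p\leq1$ and $z'=z_t$. Taking $z=z_t$
and recalling that $a=q/2$, we get, when $\beta(t)>0$,
\begin{equation}\label{dbl}
\beta(2t)^r\geq2^r\beta(t)^r(1-e(t)),\qquad
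e(t)=C\big[(1+t\sqrt N)\,\beta(t)^{-q/2}\big]^{\gamma r}.
\end{equation}
Let $k_0$ be the largest integer with $t_{k_0}\leq1$. Note that
$t_k\sqrt N\,2^{-kq/2}=t_k^{1-q/2}$. Hence, if $A>0$ and $\beta(t_k)\geq2^{k-1}A$,
then
$$e(t_k)\leq e_k:=CA^{-q\gamma r/2}\big(2^{-kq/2}+t_k^{1-q/2}\big)^{\gamma r}.$$
Summing two geometric series gives $\sum_{k=0}^{k_0}e_k\leq CA^{-q\gamma r/2}$,
with a constant independent of $N$. So there is $A_q$ such that this sum is at
most $1-2^{-r}$ when $A\geq A_q$. In that case, \eqref{dbl} gives by induction on
$k\leq k_0$
$$\beta(t_k)^r\geq2^{kr}A^r\prod_{i<k}(1-e_i)\geq(2^{k-1}A)^r.$$
As $2^{k_0}>N^{1/q}/2$, we get $\beta(t_{k_0})\geq AN^{1/q}/4$, and \eqref{up}
forces $A\leq4\cdot3^{1/r}$. In all cases $A\leq\max\{A_q,4\cdot3^{1/r}\}$.
\end{proof}

\subsection{Extension to other algebras}

In the proof of Theorem \ref{main}, the restrictions of $f$ to the spaces $S_p^n$
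were used separately. It therefore applies to any sequence of maps
$f_n:S_p^n\to L_q(\M_n)$, with $\inf_n\rho_{f_n}$ and $\sup_n\omega_{f_n}$ in place
of $\rho_f$ and $\omega_f$. So the necessity of condition (4) in Theorem
\ref{class}, as well as Corollary \ref{snow}, hold for every domain that contains
all the $S_p^n$ linearly and isometrically. This includes the $L_p$-space of any
factor of type $\mathrm{II}_1$.

Two questions are left undecided. For $q<p<2$, the algebra $\M$ in Theorem
\ref{class} is not $B(\ell_2)$, and we do not know whether $S_p$ embeds coarsely
into $S_q$ itself. We also do not know whether $S_1$ embeds coarsely into some
uniformly convex Banach space, since Theorem \ref{maz} has no known substitute in
that generality.

\end{document}
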